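\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Def}{\bf Definition}[section]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Pro}[Def]{\bf Proposition}
\newtheorem*{Que}{\bf Question}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{ProA}[ThmA]{\bf Proposition}
\newtheorem{CorA}[ThmA]{\bf Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{\bf On non-uniqueness of prime factorizations \\ of $\rm\bf II_1$ factors}
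\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $\rm II_1$ factor is prime if it is not a tensor product of two $\rm II_1$ factors. We show that a $\rm II_1$ factor can have prime factorizations of different lengths. There is a prime $\rm II_1$ factor $P$ with $P\ovt P\simeq P\ovt P\ovt P$. For each $n\geq 3$, there is also a tensor product of two non-amenable prime $\rm II_1$ factors which is a tensor product of $n$ such factors. The examples have non-separable preduals and are constructed in ZFC. The same construction gives, in ZFC, a hyperfinite $\rm II_1$ factor with trivial fundamental group and a simple nuclear C$^*$-algebra which is not isomorphic to its opposite.
\end{abstract}

\section{\bf Introduction and main theorems}

A $\rm II_1$ factor $M$ is called \textit{prime} if in every decomposition $M=X\ovt Y$ one of the two factors is finite dimensional. The first examples were found by Popa, who showed that free groups on uncountably many generators give prime factors \cite{Po83}. Examples with separable predual came later, through the work of Ge on free group factors \cite{Ge98} and that of Ozawa on hyperbolic groups \cite{Oz03}.

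Ozawa and Popa then discovered that a tensor product of hyperbolic group factors remembers its components \cite{OP03}. Such \textit{unique prime factorization} theorems are now available for many classes; see \cite{Pe06,SW11,Is14,HI15,Ho15,Is16,DHI16,IM19}. Non-separable factors continue to be studied from this point of view. Primeness of ultraproducts is treated in \cite{FV25}, and the recent preprint \cite{UF26} classifies the tensor decompositions of finite tensor products of ultrapowers.

Since $M\ovt N\simeq M^t\ovt N^{1/t}$ for all $t>0$, a component can be recovered at best up to \textit{stable isomorphism}, that is, up to amplification. Each of the above theorems depends on special features of the factors involved, and they leave the general problem open.

\begin{Que}
Suppose that $M_1\ovt\cdots\ovt M_m\simeq N_1\ovt\cdots\ovt N_n$, where all $M_i$ and $N_j$ are prime $\rm II_1$ factors. Must we have $m=n$, with $M_i$ stably isomorphic to $N_i$ after a permutation?
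\end{Que}

Two earlier results come close to a negative answer. Hoff showed that for factors with property Gamma the components need not be unique up to stable \textit{unitary conjugacy} \cite[Theorem B]{Ho15}. His decompositions differ by an automorphism, so their components are isomorphic. Isono and Marrakchi constructed full factors which have no prime factorization at all \cite{IM19}. We know of no earlier $\rm II_1$ factor with two prime factorizations that differ in the sense of the Question.

Isono pointed out that prime factors are the analogue of \textit{irreducible} elements in arithmetic, while uniqueness of factorization is a consequence of Euclid's lemma \cite{Is14,Is16}. He called $M$ \textit{strongly prime} if, for an arbitrary $\rm II_1$ factor $B$ and any decomposition $M\ovt B=X\ovt Y$, the factor $M$ can be conjugated into an amplification of $X$ or of $Y$. Factorizations into strongly prime factors are unique \cite[Proposition D]{Is16}. Our first theorem shows that irreducibility alone does not even determine the number of components.

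\begin{ThmA}\label{thmA}
The following statements hold.
\begin{itemize}
\item[$(1)$] There is a prime $\rm II_1$ factor $P$ such that $P\ovt P\simeq P\ovt P\ovt P$. In particular, $P\ovt P$ has prime factorizations of every length $n\geq2$.
\item[$(2)$] For every $n\geq 3$, there are non-amenable prime $\rm II_1$ factors $M_1,M_2,N_1,\ldots,N_n$ such that
$$M_1\ovt M_2\simeq N_1\ovt\cdots\ovt N_n.$$
\end{itemize}
\end{ThmA}

Like the first prime factors of Popa, these examples are not separable: their $L^2$-spaces have dimension $\cc=2^{\aleph_0}$. Thus we answer the Question for general $\rm II_1$ factors, but we do not settle its restriction to factors with separable predual. No axiom beyond ZFC is used.

Theorem \ref{thmA} rests on a result which transfers the arithmetic of a ring to tensor powers of a factor. Let $\Bbbk=\Z/3\Z$. By a \textit{$*$-domain} we mean a countably infinite unital $\Bbbk$-algebra $\Lambda$ without zero divisors, equipped with a $\Bbbk$-linear involution such that $(\lambda\mu)^*=\mu^*\lambda^*$. For a rectangular matrix $T$ over $\Lambda$ we put $(T^*)_{ij}=T_{ji}^*$, and we call $T$ \textit{invertible} if it has a two-sided inverse. A factor is \textit{hyperfinite} if it is generated by a directed family of finite dimensional subfactors. We write $\mathcal F(M)=\{t>0\mid M^t\simeq M\}$ for the fundamental group.

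\begin{ThmA}\label{thmB}
For every $*$-domain $\Lambda$, there is a hyperfinite $\rm II_1$ factor $P$ with $\dim L^2(P)=\cc$ which has the following properties for all $m,n\geq1$.
\begin{itemize}
\item[$(1)$] $P$ is prime.
\item[$(2)$] $P^{\ovt m}$ is stably isomorphic to $P^{\ovt n}$ (resp.\ to $(P^{\op})^{\ovt n}$) if and only if there is an invertible $n\times m$ matrix $T$ over $\Lambda$ with $T^*T=1$ (resp.\ $T^*T=-1$). In this case the two factors are isomorphic.
\item[$(3)$] $\mathcal F(P^{\ovt n})=\{1\}$.
\item[$(4)$] Every bounded central sequence in $P^{\ovt n}$ is asymptotically scalar.
\end{itemize}
\end{ThmA}

For Theorem \ref{thmA} we take $\Lambda$ to be a Leavitt algebra. A polynomial ring already gives two inequivalent factorizations of the same length.

\begin{CorA}\label{corC}
There is a prime hyperfinite $\rm II_1$ factor $P$ with $\mathcal F(P)=\{1\}$ which is not stably isomorphic to $P^{\op}$, although
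$$P\ovt P\simeq P^{\op}\ovt P^{\op}.$$
There is also a simple unital nuclear C$^*$-algebra of density character $\cc$ which is not isomorphic to its opposite.
\end{CorA}

Assuming Jensen's diamond principle, Farah and Hirshberg constructed simple nuclear C$^*$-algebras not isomorphic to their opposites \cite{FH17}. Under the same assumption they obtained a hyperfinite $\rm II_1$ factor which is not isomorphic to its opposite, has trivial fundamental group, and has no outer automorphisms \cite{FH19}. Corollary \ref{corC} gives all these conclusions except the last one without the additional axiom.

The proof of Theorem \ref{thmB} uses \textit{partial flips}, that is, automorphisms of $P\ovt P$ which exchange the two copies of one tensor component of $P$. They appear in Isono's study of infinite tensor products \cite[Lemma 4.4]{Is16}, where the idea is credited to Ioana, and they were developed into a classification tool in \cite{IM19}. We build $P$ from a symplectic space over $\Bbbk$ in such a way that every automorphism of $P\ovt P$ gives a $2\times2$ matrix over $\Lambda$. As $\Lambda$ has no zero divisors, the matrix of a partial flip is diagonal or anti-diagonal, and this forces one component to be finite dimensional.

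The plan of obtaining exotic decompositions by prescribing a ring of endomorphisms is borrowed from abelian group theory \cite{Co63}, as is the elimination of unwanted maps by transfinite induction \cite{CG85}. Non-separable algebras defined by commutation relations were used for other purposes in \cite{FK10}.

To obtain non-amenable examples, we apply the argument by which Isono proves strong primeness. Its advantage is that it requires nothing of the complementary algebra. We can therefore use it with the factors of Theorem \ref{thmB}, and we can iterate it.

\begin{ProA}\label{proD}
Let $P$ be any prime $\rm II_1$ factor, $\Gamma=\F_2$ the free group, and $\Gamma_0\neq\Gamma$ a normal subgroup of finite index. Let $r\geq1$, and let $\Gamma^r$ act on $P$ through an outer action of $(\Gamma/\Gamma_0)^r$. Then $P\rtimes\Gamma^r$ is a non-amenable prime $\rm II_1$ factor.
\end{ProA}

\section{\bf Preliminaries}

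Von Neumann algebras are equipped with a faithful normal tracial state $\tau$, and $E_B$ denotes the trace preserving expectation onto a subalgebra $B$. Separability is assumed only where we say so.

\subsection*{\bf Popa's intertwining technique}

For unital subalgebras $A,B\subset M$, we write $A\not\preceq_MB$ if there is a net of unitaries $a_i\in A$ with $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in M$. Otherwise we write $A\preceq_MB$ \cite{Po03}.

\begin{Lem}\label{intertwining}
The following statements hold.
\begin{itemize}
\item[$(1)$] {\rm\cite[Lemma 3.5]{Va08}} If $A\preceq_MB$, then $B'\cap M\preceq_MA'\cap M$.
\item[$(2)$] {\rm\cite[Proposition 12]{OP03}} Let $M=X\ovt Y$ and $N\subset M$ be $\rm II_1$ factors such that $N'\cap M$ is a factor. If $N\preceq_MX$, then there are $t>0$, a decomposition $M=X^t\ovt Y^{1/t}$, and a unitary $u\in M$ with $uNu^*\subset X^t$.
\item[$(3)$] {\rm\cite[Corollary F.14]{BO08}} If $M$ has separable predual and $A\not\preceq_MB$, then $A$ has an abelian subalgebra $A_0$ with $A_0\not\preceq_MB$.
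\end{itemize}
\end{Lem}

Recall that $A$ is \textit{amenable relative to $B$} in $M$ if $E_A$ extends to a conditional expectation from $\langle M,B\rangle$ onto $A$. This property passes to subalgebras of $A$. A crossed product $B\rtimes\Gamma$ is amenable relative to $B$ only if $\Gamma$ is amenable.

\begin{Thm}[{\cite[Theorem 1.4]{PV12}}]\label{PV}
Let $M=B\rtimes\F_2$ for a trace preserving action, and let $A\subset M$ be amenable relative to $B$. Then $A\preceq_MB$, or the algebra generated by the normalizer of $A$ is amenable relative to $B$.
\end{Thm}

\subsection*{\bf Outer automorphisms and corners}

Let $A,Q$ be $\rm II_1$ factors, $q\in Q$ a nonzero projection, and $\theta\colon A\to qQq$ an isomorphism. Through the usual identification of $\Out(qQq)$ with $\Out(Q)$, it induces a group isomorphism $\theta_*\colon\Out(A)\to\Out(Q)$. We have $\theta_*[\alpha]=[\beta]$ if and only if there is a nonzero $x\in qQ$ such that
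\begin{equation}\label{out}
\theta(\alpha(a))\,x=x\,\beta(\theta(a)),\qquad a\in A.
\end{equation}
By factoriality, any such $x$ is a scalar multiple of a partial isometry from $\beta(q)$ onto $q$.

\subsection*{\bf Baire category}

We use two classical facts. First, an analytic subgroup of a Polish group is either open or meager \cite[Theorems 9.9 and 21.6]{Ke95}. Second, if $O$ is a nonempty Polish space without isolated points and $\mathcal R\subset O\times O$ is meager, then there is a Cantor set $Y\subset O$ such that $(y,y')\notin\mathcal R$ for all distinct $y,y'\in Y$. This is Mycielski's theorem \cite[Theorem 19.1]{Ke95}.

\section{\bf Some observations on Weyl factors}

Put $\zeta=e^{2\pi i/3}$. A \textit{symplectic space} is a $\Bbbk$-vector space $E$ with a non-degenerate alternating bilinear form $\omega$. Let $W(E)=W(E,\omega)$ be the twisted group von Neumann algebra generated by unitaries $u_v$, $v\in E$, with
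$$u_vu_w=\zeta^{-\omega(v,w)}u_{v+w},\qquad \tau(u_v)=\delta_{v,0}.$$
Since $-2=1$ in $\Bbbk$, we have $u_vu_wu_v^*=\zeta^{\omega(v,w)}u_w$. Orthogonal sums correspond to tensor products, and $W(E,-\omega)=W(E,\omega)^{\op}$. For a subspace $F\subset E$, we write $W(F)$ for the subalgebra generated by the $u_v$ with $v\in F$.

The compact group $E^\vee=\mathrm{Hom}(E,\Bbbk)$ acts on $W(E)$ by $\alpha_f(u_v)=\zeta^{f(v)}u_v$. For $v\in E$ put $\hat v=\omega(v,\cdot)$, so that $\alpha_{\hat v}=\Ad u_v$. By non-degeneracy, $\widehat E=\{\hat v\mid v\in E\}$ is dense in $E^\vee$.

If $x\in W(E)$ satisfies $xa=\alpha_f(a)x$ for all $a$, then every $v$ in the Fourier support of $x$ satisfies $\hat v=f$. Hence $W(E)$ is a factor, and
\begin{equation}\label{inner}
\alpha_f \text{ is inner if and only if } f\in\widehat E.
\end{equation}
Every finite dimensional subspace $F\subset E$ satisfies $F^{\perp\perp}=F$ and is contained in a non-degenerate finite dimensional subspace. If $F$ is itself non-degenerate, then $W(F)$ is a matrix algebra and $W(E)=W(F)\ovt W(F^\perp)$. In particular $W(E)$ is a hyperfinite $\rm II_1$ factor whenever $E$ is infinite.

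In the rest of this section, $E$ and $E'$ are \textit{countably infinite} symplectic spaces.

\begin{Lem}\label{ergodic}
Let $(x_j)_j$ be a bounded sequence in $W(E)$ such that $\|\alpha_f(x_j)-x_j\|_2\to0$ for every $f\in E^\vee$. Then $\|x_j-\tau(x_j)\|_2\to0$.
\end{Lem}
\begin{proof}
We have $\int\alpha_f(x)\,df=\tau(x)$ for the Haar measure, so this follows from dominated convergence.
\end{proof}

\begin{Lem}\label{haar}
Let $h\in W(E)$ be a Haar unitary. Then there is $f\in E^\vee$ such that $\alpha_f(h)\otimes1$ and $h\otimes1$ are not unitarily conjugate in $W(E)\ovt W(E)$.
\end{Lem}
\begin{proof}
Suppose that there is no such $f$. Let $w$ run through a countable $\|\cdot\|_2$-dense set of unitaries in $W(E)\ovt W(E)$. The closed sets
$$C_w=\{f\in E^\vee\mid \|\alpha_f(h^j)\otimes1-w(h^j\otimes1)w^*\|_2\leq1/4\ \text{ for all } j\in\Z\}$$
then cover $E^\vee$. By the Baire category theorem, one of them contains a coset of $F^\circ=\{f\mid f|_F=0\}$ for some finite dimensional $F\subset E$. It follows that $\|\alpha_f(h^j)-h^j\|_2\leq1/2$ for all $f\in F^\circ$ and all $j$. Averaging over $F^\circ$ gives $\|E_{W(F)}(h^j)-h^j\|_2\leq1/2$. This is impossible, because $W(F)$ is finite dimensional and $h^j\to0$ weakly.
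\end{proof}

The next lemma shows that the action of $E^\vee$, taken modulo inner automorphisms, remembers the form up to a finite dimensional error, as well as the normalization of the trace.

\begin{Lem}\label{form}
Let $\theta\colon W(E,\omega)\to qW(E',\omega')q$ be an isomorphism, and let $T\colon E\to E'$ be a linear bijection such that $\theta_*[\alpha_{g\circ T}]=[\alpha_g]$ for all $g\in(E')^\vee$.
\begin{itemize}
\item[$(1)$] There is a finite dimensional $F\subset E$ with $\omega'(Tv,Tw)=\omega(v,w)$ for all $v,w\in F^\perp$.
\item[$(2)$] If this equation holds for all $v,w\in E$, then $q=1$.
\end{itemize}
\end{Lem}
\begin{proof}
Put $Q=W(E')$. Fix an increasing sequence of non-degenerate finite dimensional subspaces $F_j$ with union $E$. We first show that for any choice of $v_j\in F_j^\perp$, there are scalars $c_j$ of modulus one such that
\begin{equation}\label{asymptotic}
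\|\theta(u_{v_j})-c_j\,q\,u_{Tv_j}\|_2\to0.
\end{equation}

The sequence $(u_{v_j})_j$ is central in $W(E)$. Take partial isometries $s_1=q,s_2,\ldots,s_l\in Q$ with $s_i^*s_i\leq q$ and $\sum_is_is_i^*=1$. Then $z_j=\sum_is_i\theta(u_{v_j})s_i^*$ is a bounded central sequence in $Q$ with $qz_j=\theta(u_{v_j})$. Fix $g\in(E')^\vee$. By \eqref{out}, there is a partial isometry $x$ from $\alpha_g(q)$ onto $q$ such that
$$\alpha_g(q)\alpha_g(z_j)=\zeta^{g(Tv_j)}\,x^*z_jx\quad\text{for all }j.$$
Hence the central sequence $d_j=\alpha_g(z_j)-\zeta^{g(Tv_j)}z_j$ satisfies $\|\alpha_g(q)d_j\|_2\to0$. Since $Q$ is a factor, we get $\|d_j\|_2\to0$. Thus $z_ju_{Tv_j}^*$ is asymptotically fixed by every $\alpha_g$, and it is asymptotically scalar by Lemma \ref{ergodic}. This gives \eqref{asymptotic} for some scalars $c_j$. Comparing $2$-norms shows that $|c_j|\to1$, so we may take $|c_j|=1$.

(1) If no $F_j$ has the required property, choose $v_j,w_j\in F_j^\perp$ with $\omega'(Tv_j,Tw_j)\neq\omega(v_j,w_j)$. Apply $\theta$ to the relation $u_{v_j}u_{w_j}=\zeta^{\omega(v_j,w_j)}u_{w_j}u_{v_j}$ and use \eqref{asymptotic} for both sequences. We obtain
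$$|\zeta^{\omega'(Tv_j,Tw_j)}-\zeta^{\omega(v_j,w_j)}|\,\|q\|_2\to0,$$
which is a contradiction.

(2) By \eqref{asymptotic}, there is $F=F_j$ such that $|\tau(\theta(u_v)u_{Tv}^*)|\geq\tau(q)/2$ for all $v\in F^\perp$. Since $T$ preserves the forms, the formula $\pi(v)\xi=\theta(u_v)\xi u_{Tv}^*$ defines a unitary representation of the abelian group $F^\perp$ on $qL^2(Q)$. Its coefficient at the vector $q$ is bounded away from zero. So $\pi$ is not weakly mixing, and it has an eigenvector $\xi\neq0$. Write the eigenvalue as $v\mapsto\zeta^{f(v)}$ with $f\in E^\vee$, and define an isomorphism $\rho\colon W(E)\to Q$ by $\rho(u_v)=\zeta^{f(v)}u_{Tv}$.

The polar part $y$ of $\xi$ satisfies $\theta(a)y=y\rho(a)$ for all $a\in W(F^\perp)$. Therefore $y^*y\in\rho(W(F))$ and $yy^*\in\theta(W(F))$, where $W(F)\simeq\M_d$ for some $d$. Cutting down $y$, we may assume that $y^*y$ is minimal in $\rho(W(F))$. Then
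$$yy^*Qyy^*=y\rho(W(F^\perp))y^*=\theta(W(F^\perp))yy^*,$$
so $yy^*$ is minimal in $\theta(W(F))$. We conclude that $1/d=\tau(y^*y)=\tau(yy^*)=\tau(q)/d$.
\end{proof}

\section{\bf A rigid symplectic module}

Fix a $*$-domain $\Lambda$ and regard $\cc$ as an initial ordinal. Let $V$ be the free left $\Lambda$-module with basis $(e_\gamma)_{\gamma<\cc}$. For $S\subset\cc$ put
$$V_S=\bigoplus_{s\in S}\Lambda e_s,\qquad K_S=V_S^\vee=\mathrm{Hom}_\Bbbk(V_S,\Bbbk).$$
Thus for an ordinal $\gamma$, the module $V_\gamma$ is spanned by the $e_s$ with $s<\gamma$. We write $f|_S$ for the restriction of a functional to $V_S$. If $S$ is countable and nonempty, then $K_S$ is a compact metrizable group without isolated points.

We make $K_S$ a left $\Lambda$-module by $(\lambda f)(v)=f(\lambda^*v)$. Since $\Lambda$ has no zero divisors, \textit{each nonzero $\lambda\in\Lambda$ acts injectively on $V_S$ and surjectively on $K_S$.}

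We call an alternating $\Bbbk$-bilinear form $\omega$ on $V_S$ \textit{compatible} if $\omega(\lambda v,w)=\omega(v,\lambda^*w)$ for all $\lambda,v,w$. This says that $v\mapsto\hat v$ is $\Lambda$-linear. Given a compatible form on $V_\gamma$ and any $f\in K_\gamma$, we obtain a compatible form on $V_{\gamma+1}$ by
\begin{equation}\label{extension}
\omega(v+\lambda e_\gamma,\,w+\mu e_\gamma)=\omega(v,w)+f(\lambda^*w)-f(\mu^*v),\qquad v,w\in V_\gamma.
\end{equation}
For this form we have $\hat e_\gamma|_\gamma=f$.

The following proposition contains all the set theory that we need. For $\lambda\in\Lambda^n$ and $f\in K_S$, we write $\lambda f=(\lambda_if)_i\in K_S^n$.

\begin{Pro}\label{rigid}
There is a non-degenerate compatible form $\omega$ on $V$ with the following property. Let $S\subset\cc$ be countable and nonempty, let $n\geq1$, and let $G\subset K_S\times K_S^n$ be an analytic subgroup such that
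\begin{itemize}
\item[$\rm(a)$] for every $f\in K_S$, there are at most countably many $g$ with $(f,g)\in G$;
\item[$\rm(b)$] for every $v\in V$, there is $w\in V^n$ with $(\hat v|_S,\hat w|_S)\in G$.
\end{itemize}
Then there is $\lambda\in\Lambda^n$ such that $\{f\in K_S\mid(f,\lambda f)\in G\}$ is open.
\end{Pro}
\begin{proof}
Call an analytic subgroup $G\subset K_S\times K_S^n$ \textit{wild} if it satisfies (a) and the conclusion fails for it. This notion does not involve $\omega$. We have to arrange that (b) fails for every wild $G$.

Consider all quadruples $(S,n,G,O)$ in which $G\subset K_S\times K_S^n$ is wild and $O\subset K_S$ is open and nonempty. There are $\cc$ of them. List them as $(S_\gamma,n_\gamma,G_\gamma,O_\gamma)_{\gamma<\cc}$, with each quadruple occurring $\cc$ times, and call $\gamma$ \textit{active} if $S_\gamma\subset\gamma$. As $\cc$ has uncountable cofinality, every quadruple occurs at an active stage.

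We define $\omega$ on $V_\gamma$ by induction, taking unions at limit ordinals. At an inactive stage we use \eqref{extension} with $f=0$. At an active stage we choose $f_\gamma\in O_\gamma$ and use \eqref{extension} with $\tilde f_\gamma$. Here, for $f\in K_{S_\gamma}$, we denote by $\tilde f\in K_\gamma$ the extension which vanishes on $V_{\gamma\setminus S_\gamma}$. The induction hypothesis is
\begin{equation}\tag{$*_\gamma$}
(f_\beta,\hat w|_{S_\beta})\notin G_\beta\quad\text{for all active }\beta<\gamma\text{ and all }w\in V_\gamma^{n_\beta}.
\end{equation}
It passes to limit ordinals since vectors have finite support. It is preserved at inactive stages, because there $\hat e_\gamma|_\gamma=0$.

Let $\gamma$ be active and assume $(*_\gamma)$. Let $Z\subset K_{S_\gamma}$ be the union of the countably many subgroups
\begin{align*}
H_\lambda&=\{f\mid(f,\lambda f)\in G_\gamma\},&&\lambda\in\Lambda^{n_\gamma},\\
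H_{\mu,s}&=\{f\mid(\mu f)|_{\{s\}}=0\},&&\mu\in\Lambda\setminus\{0\},\ s\in S_\gamma.
\end{align*}
Each $H_\lambda$ is analytic and not open, hence meager. Each $H_{\mu,s}$ is the kernel of a continuous surjection onto the infinite group $K_{\{s\}}$, so it is also meager. By Mycielski's theorem, there is a Cantor set $Y\subset O_\gamma$ such that $f-f'\notin Z$ for all distinct $f,f'\in Y$.

We now count the elements $f\in Y$ for which the choice $f_\gamma=f$ violates $(*_{\gamma+1})$. An element of $V_{\gamma+1}^n$ has the form $w+\lambda e_\gamma$ with $w\in V_\gamma^n$ and $\lambda\in\Lambda^n$. There are two kinds of violation.
\begin{itemize}
\item We have $(f,\hat w|_{S_\gamma}+\lambda f)\in G_\gamma$. For fixed $w$ and $\lambda$, two solutions differ by an element of $H_\lambda$. So at most one solution lies in $Y$.
\item We have $(f_\beta,\hat w|_{S_\beta}+\lambda\tilde f|_{S_\beta})\in G_\beta$ for an active $\beta<\gamma$. Fix $\beta$, $w$ and $\lambda$, and suppose that there is a solution. By $(*_\gamma)$ it satisfies $\lambda\tilde f|_{S_\beta}\neq0$. So some coordinate $\mu$ of $\lambda$ is nonzero, and there is $s\in S_\beta\cap S_\gamma$. Since differences of distinct elements of $Y$ avoid $H_{\mu,s}$, the map $f\mapsto\lambda\tilde f|_{S_\beta}$ is injective on $Y$. By condition (a) for $G_\beta$, at most countably many solutions lie in $Y$.
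\end{itemize}
In total, at most $|\gamma|+\aleph_0<\cc$ elements of $Y$ are excluded. We choose $f_\gamma$ among the remaining ones, and the induction continues.

If $G$ is wild, then $G=G_\gamma$ at some active stage, and (b) fails for $v=e_\gamma$. Finally, let $0\neq v\in V$ and let $S$ be its support. The subgroup $\{0\}\subset K_S\times K_S$ is wild, so there is an active $\gamma$ with $S_\gamma=S$ and $O_\gamma=\{f\mid f(v)\neq0\}$. Then $\omega(e_\gamma,v)=f_\gamma(v)\neq0$. Hence $\omega$ is non-degenerate.
\end{proof}

\section{\bf Proof of Proposition \ref{proD}}

The following lemma is Isono's argument for strong primeness (see \cite[Theorem 5.1.1]{Is14} and \cite[Section 5]{Is16}), preceded by a reduction to the separable case.

\begin{Lem}\label{locate}
Let $M=B\rtimes\F_2$ for a trace preserving action on any finite von Neumann algebra $B$. If $M=X\ovt Y$, then $X\preceq_MB$ or $Y\preceq_MB$.
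\end{Lem}
\begin{proof}
Suppose that neither holds. Since $\F_2$ is countable, there are sequences of unitaries $x_j\in X$ and $y_j\in Y$ each of whose Fourier coefficients tends to $0$ in $\|\cdot\|_2$.

Every countable subset of $M$ lies in $B_1\rtimes\F_2$ for a separable invariant $B_1\subset B$. It also lies in $X_1\ovt Y_1$ for separable $X_1\subset X$ and $Y_1\subset Y$. Alternating these two steps, we find a separable invariant $B_0\subset B$ such that $M_0=B_0\rtimes\F_2$ contains all $x_j,y_j$ and is generated by $X_0=X\cap M_0$ and $Y_0=Y\cap M_0$. The two sequences show that $X_0\not\preceq_{M_0}B_0$ and $Y_0\not\preceq_{M_0}B_0$.

By Lemma \ref{intertwining}(3), there is an abelian $A\subset X_0$ with $A\not\preceq_{M_0}B_0$. As $Y_0$ commutes with $A$, Theorem \ref{PV} shows that $Y_0$ is amenable relative to $B_0$. The normalizer of $Y_0$ generates $M_0$, so a second application of Theorem \ref{PV} shows that $M_0$ is amenable relative to $B_0$. This contradicts the non-amenability of $\F_2$.
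\end{proof}

\begin{proof}[Proof of Proposition \ref{proD}]
We argue by induction on $r$, starting from the prime factor $P$ at $r=0$. Put $M=P\rtimes\Gamma^r$ and $B=P\rtimes\Gamma^{r-1}$, so that $M=B\rtimes\Gamma$ and $B$ is a prime $\rm II_1$ factor. Let $N=L\Gamma_0$ be the algebra of $\Gamma_0$ in the last copy of $\Gamma$.

Outerness gives $P'\cap M=L(\Gamma_0^r)$. Every nontrivial element of $\Gamma$ has infinitely many $\Gamma_0$-conjugates, and hence
$$B'\cap M=N\quad\text{and}\quad N'\cap M=B.$$
In particular $M$ is a $\rm II_1$ factor. It is non-amenable because it contains $L\F_2$.

Suppose that $M=X\ovt Y$ with $\rm II_1$ factors $X$ and $Y$. By Lemma \ref{locate}, we may assume that $Y\preceq_MB$. Then $N\preceq_MX$ by Lemma \ref{intertwining}(1). By Lemma \ref{intertwining}(2), after changing the decomposition we may assume that $N\subset X$. Putting $F=N'\cap X$, we obtain
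$$B=N'\cap M=F\ovt Y.$$
Since $B$ is prime, $F$ is a matrix algebra. Thus $X=(F'\cap X)\ovt F$ and $M=(F'\cap X)\ovt B$. So $M$ is generated by $B$ and $B'\cap M=N$. However, these two algebras generate $B\rtimes\Gamma_0\neq M$, a contradiction.
\end{proof}

\section{\bf Proofs of main theorems}

Fix a $*$-domain $\Lambda$, take $(V,\omega)$ from Proposition \ref{rigid}, and put $P=W(V)$. This is a hyperfinite $\rm II_1$ factor with $\dim L^2(P)=\cc$. We give $V^n$ the orthogonal sum form, so that $P^{\ovt n}=W(V^n)$. An $n\times m$ matrix $U$ over $\Lambda$ acts on columns of vectors and on columns of functionals, and we have
$$\omega(Uv,w)=\omega(v,U^*w),\qquad Uf=f\circ U^*.$$

Let $\varepsilon=\pm1$ and put $A=W(V^m,\omega)$ and $Q=W(V^n,\varepsilon\omega)$. The notation $\hat w$ always refers to $\omega$, so $\Ad u_w=\alpha_{\varepsilon\hat w}$ on $Q$. For $S\subset\cc$, put $A_S=W(V_S^m)\subset A$ and $Q_S=W(V_S^n)\subset Q$.

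Let $\theta\colon A\to qQq$ be an isomorphism. A countable nonempty set $S\subset\cc$ is \textit{adapted} to $\theta$ if $\omega$ is non-degenerate on $V_S$, $q\in Q_S$, and $\theta(A_S)=qQ_Sq$. Every countable set is contained in an adapted one. Indeed, operators have countable Fourier support. So we can enlarge a countable $S$ by the countably many indices needed to express $q$, the $\theta(u_v)$ for $v\in V_S^m$, the $\theta^{-1}(qu_wq)$ for $w\in V_S^n$, and a vector not orthogonal to each nonzero element of $V_S$. We repeat this countably many times and take the union.

For adapted $S$, we write $\theta_*\colon\Out(A_S)\to\Out(Q_S)$ for the isomorphism induced by the restriction of $\theta$.

\begin{Lem}\label{matrix}
Let $S$ be adapted to $\theta$. There is a unique $n\times m$ matrix $U$ over $\Lambda$ such that
$$\theta_*[\alpha_f]=[\alpha_{Uf}]\quad\text{for all }f\in K_S^m.$$
Moreover, $U$ is invertible.
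\end{Lem}
\begin{proof}
By \eqref{inner}, only countably many $g\in K_S^n$ give inner automorphisms of $Q_S$. A nonzero matrix has uncountable range on $K_S^m$, since its nonzero entries act surjectively on $K_S$. This proves uniqueness.

For $v\in V^m$ and $w\in V^n$, put $x_{v,w}=E_{Q_S}(\theta(u_v)u_w^*)\in qQ_S$. For $a\in A_S$ we have
$$\theta(\alpha_{\hat v}(a))\,\theta(u_v)u_w^*=\theta(u_v)\theta(a)u_w^*=\theta(u_v)u_w^*\,\alpha_{\varepsilon\hat w}(\theta(a)).$$
Applying $E_{Q_S}$ and using \eqref{out}, we get
\begin{equation}\label{coefficient}
\theta_*[\alpha_{\hat v|_S}]=[\alpha_{\varepsilon\hat w|_S}]\quad\text{whenever }x_{v,w}\neq0.
\end{equation}
For each $v$ there is $w$ with $x_{v,w}\neq0$, because the numbers $\tau(x_{v,w})$ are the Fourier coefficients of $\theta(u_v)$. For each $w$ there is also $v$ with $x_{v,w}\neq0$. Otherwise $E_{Q_S}(zu_w^*)=0$ for all $z\in qQq$. Taking $z=qyu_wq$ would then give $qy\alpha_{\varepsilon\hat w}(q)=0$ for all $y\in Q_S$, which is impossible in a factor.

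For $f\in K_S$, let $f^{(i)}$ be the column with $f$ in position $i$ and zero elsewhere. For $1\leq i\leq m$, consider the subgroup
$$G_i=\{(f,g)\in K_S\times K_S^n\mid\theta_*[\alpha_{f^{(i)}}]=[\alpha_g]\}.$$
It is analytic by \eqref{out}, since the unit ball of $Q_S$ is a Polish space for $\|\cdot\|_2$. It satisfies condition (a) of Proposition \ref{rigid} by \eqref{inner}, and condition (b) by \eqref{coefficient}. So there is $\lambda\in\Lambda^n$ for which the subgroup $\{f\mid(f,\lambda f)\in G_i\}$ is open. This subgroup contains $\hat v|_S$ for every $v\in V_S$, as both automorphisms are then inner. These functionals are dense, so the subgroup is all of $K_S$. We take $\lambda$ as the $i$-th column of $U$.

The same argument applied to $\theta_*^{-1}$ gives an $m\times n$ matrix $U'$ with $\theta_*^{-1}[\alpha_g]=[\alpha_{U'g}]$ for all $g\in K_S^n$. By uniqueness, $U'U=1$ and $UU'=1$.
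\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We verify the four assertions for $P=W(V)$.

\bigskip
\noindent
{\bf Primeness.}

Suppose that $P=X\ovt Y$ with $\rm II_1$ factors $X$ and $Y$. Let $\sigma\in\Aut(P\ovt P)$ exchange the two copies of $X$ and fix the two copies of $Y$. Let $\Sigma$ be the flip of $P\ovt P$. Then $\sigma^2=\id$, and $\sigma\Sigma=\Sigma\sigma$ is the partial flip of $Y$.

Choose $S$ adapted to $\sigma$ and so large that $P_S=W(V_S)$ contains a Haar unitary of $X$ and a Haar unitary of $Y$. The set $S$ is also adapted to $\Sigma$, whose matrix in the sense of Lemma \ref{matrix} is $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By uniqueness, the matrix $U$ of $\sigma$ satisfies $UJ=JU$ and $U^2=1$. Hence
$$U=\begin{pmatrix}\lambda&\mu\\\mu&\lambda\end{pmatrix},\qquad(\lambda+\mu)^2=(\lambda-\mu)^2=1.$$
Since $\Lambda$ has no zero divisors, both $\lambda+\mu$ and $\lambda-\mu$ belong to $\{1,-1\}$. As $2$ is invertible in $\Bbbk$, either $\lambda=0$ or $\mu=0$. Exchanging $X$ and $Y$ replaces $U$ by $UJ$, so we may assume that $\mu=0$.

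For every $f\in K_S$, there is now a unitary $w_f\in P_S\ovt P_S$ such that
$$\sigma\circ(\alpha_f\otimes\id)\circ\sigma=\Ad w_f\circ(\alpha_{\lambda f}\otimes\id)\quad\text{on }P_S\ovt P_S.$$
Let $h\in X\cap P_S$ be a Haar unitary, so that $\sigma(1\otimes h)=h\otimes1$. Evaluating the last equation at $1\otimes h$ and applying $\sigma$, we obtain
$$\alpha_f(h)\otimes1=\sigma(w_f)(h\otimes1)\sigma(w_f)^*\quad\text{for all }f\in K_S.$$
This contradicts Lemma \ref{haar}, and (1) follows.

\bigskip
\noindent
{\bf Isomorphisms and fundamental groups.}

An invertible $n\times m$ matrix $T$ with $T^*T=\varepsilon$ is an isomorphism from $(V^m,\omega)$ onto $(V^n,\varepsilon\omega)$, so it gives $A\simeq Q$. Conversely, let $\theta\colon A\to qQq$ be an isomorphism. We show that such a matrix exists and that $q=1$.

Take an adapted $S$ and the matrix $U$ of Lemma \ref{matrix}, and put $T=(U^*)^{-1}$. Since $(Uf)\circ T=f$, Lemma \ref{form} applies to $T\colon V_S^m\to V_S^n$. Put $D=\varepsilon T^*T-1$. By Lemma \ref{form}(1), there is a finite dimensional $F\subset V_S^m$ such that $\omega(Dv,w)=0$ for all $v,w\in F^\perp$, where complements are taken in $V_S^m$. Thus $D(F^\perp)\subset F^{\perp\perp}=F$, and $D$ has finite dimensional range on $V_S^m$. A nonzero entry of $D$ would act injectively on the infinite dimensional space $V_S$, so $D=0$. Hence $T^*T=\varepsilon$, and Lemma \ref{form}(2) gives $q=1$.

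If two $\rm II_1$ factors are stably isomorphic, then one of them is isomorphic to a corner of the other. The case where $Q$ is a corner of $A$ reduces to the one above by exchanging $m$ and $n$, and by passing to opposite algebras if $\varepsilon=-1$. In either case the corner is the whole algebra. This proves (2) and (3).

\bigskip
\noindent
{\bf Central sequences.}

Let $(x_j)_j$ be a bounded central sequence in $W(V^n)$. Choose a countable nonempty $S$ such that $\omega$ is non-degenerate on $V_S$ and all $x_j$ lie in $W(V_S^n)$. For each $i$, the Borel subgroup
$$H_i=\{f\in K_S\mid\|\alpha_{f^{(i)}}(x_j)-x_j\|_2\to0\}$$
contains $\hat v|_S$ for all $v\in V$, because these functionals are implemented by unitaries in $W(V^n)$. Proposition \ref{rigid}, applied to $G=H_i\times\{0\}\subset K_S\times K_S$, shows that $H_i$ is open. It is also dense, so $H_i=K_S$. Now Lemma \ref{ergodic} gives (4).
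\end{proof}

For $n\geq3$, let $\Lambda_n$ be the Leavitt algebra $L_\Bbbk(2,n)$. It is the unital $\Bbbk$-algebra generated by the entries of an $n\times2$ matrix $U$ and a $2\times n$ matrix $U'$, subject only to the relations $U'U=1$ and $UU'=1$.

\begin{Thm}[{\cite{Le56,Co66}; see also \cite{HP17}}]\label{leavitt}
The algebra $\Lambda_n$ is nonzero and has no zero divisors.
\end{Thm}

The formula $U_{ji}^*=U'_{ij}$ defines an involution on $\Lambda_n$ for which $U'=U^*$. The algebra is countable, and it is infinite because $U$ is a bijection from $\Lambda_n^2$ onto $\Lambda_n^n$. So $\Lambda_n$ is a $*$-domain.

\begin{proof}[Proof of Theorem \ref{thmA}]
Assertion (1) follows from Theorem \ref{thmB} with $\Lambda=\Lambda_3$.

For (2), take $\Lambda=\Lambda_n$ and $P=W(V)$. We first check that no entry of $U$ has a right inverse. Choose a bijection $\{1,2\}\times\N\to\{1,\ldots,n\}\times\N$ such that each $\{j\}\times\N$ meets the images of both $\{1\}\times\N$ and $\{2\}\times\N$. Its linear extension is an invertible $n\times2$ matrix of operators on $\bigoplus_\N\Bbbk$, so it defines a representation of $\Lambda$. No $U_{ji}$ is surjective in this representation, and hence $U_{ji}\Lambda\neq\Lambda$.

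It follows that $V/U_{ji}V$ has dimension $\cc$. So there are $2^\cc$ functionals which vanish on $U_{ji}V$, while $\widehat V$ has only $\cc$ elements.

Fix a partition $\{1,\ldots,n\}=I_1\sqcup I_2$ into nonempty sets. For $j\in I_i$, let $i'$ be the other element of $\{1,2\}$, and choose $g_j\in V^\vee\setminus\widehat V$ vanishing on $U_{ji'}V$. Then $U_{ji'}^*g_j=0$. Putting $f_j=U_{ji}^*g_j$, we have
\begin{equation}\label{tags}
U^*g_j^{(j)}=f_j^{(i)},\quad\text{that is,}\quad Uf_j^{(i)}=g_j^{(j)}\qquad(j\in I_i).
\end{equation}
The columns $g_1^{(1)},\ldots,g_n^{(n)}$ are $\Bbbk$-linearly independent modulo $\widehat V^n$, and $U$ maps $\widehat V^2$ onto $\widehat V^n$. Therefore, for each $i$, the family $(f_j)_{j\in I_i}$ is linearly independent modulo $\widehat V$.

Fix a surjective homomorphism $\chi\colon\Gamma=\F_2\to\Bbbk$. For $f\in V^\vee$, the \textit{action given by $f$} is the action $s\mapsto\alpha_{\chi(s)f}$ of $\Gamma$ on $P$. Define
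$$M_i=P\rtimes\Gamma^{I_i}\quad(i=1,2),\qquad N_j=P\rtimes\Gamma\quad(j=1,\ldots,n).$$
In $M_i$, the $j$-th copy of $\Gamma$ has the action given by $f_j$. In $N_j$, the group $\Gamma$ has the action given by $g_j$. By \eqref{inner} and the linear independence above, these actions factor through outer actions of $\Bbbk^{I_i}$ and of $\Bbbk$, respectively. By Theorem \ref{thmB}(1) and Proposition \ref{proD}, all $M_i$ and $N_j$ are non-amenable prime $\rm II_1$ factors.

The isomorphism $W(V^2)\to W(V^n)$, $u_v\mapsto u_{Uv}$, carries $\alpha_f$ to $\alpha_{Uf}$. By \eqref{tags} it is $\Gamma^n$-equivariant, and we conclude that
$$M_1\ovt M_2=W(V^2)\rtimes\Gamma^n\simeq W(V^n)\rtimes\Gamma^n=N_1\ovt\cdots\ovt N_n.\qedhere$$
\end{proof}

\section{\bf Proof of Corollary \ref{corC}}

Apply Theorem \ref{thmB} to the polynomial ring $\Lambda=\Bbbk[x]$ with the trivial involution. The resulting factor $P=W(V)$ is prime and has trivial fundamental group. The units of $\Lambda$ are $\pm1$, and neither of them has square $-1$. Hence $P$ is not stably isomorphic to $P^{\op}$. On the other hand, the invertible matrix
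$$T=\begin{pmatrix}1&1\\1&-1\end{pmatrix}$$
satisfies $T^*T=2=-1$, so $P\ovt P\simeq P^{\op}\ovt P^{\op}$.

Let $\mathcal A\subset P$ be the C$^*$-algebra generated by the $u_v$, $v\in V$. It has density character $\cc$, and it is the closure of the directed union of the matrix algebras $W(F)$, where $F\subset V$ is finite dimensional and non-degenerate. So $\mathcal A$ is simple and nuclear, and it has a unique tracial state. An isomorphism $\mathcal A\simeq\mathcal A^{\op}$ would preserve this trace and extend to an isomorphism $P\simeq P^{\op}$. Therefore no such isomorphism exists.

\section{\bf Some remarks on the separable case}

Non-separability is essential to this construction. For each countable nonempty $S$ on which $\omega$ is non-degenerate, $W(V_S)$ is the separable hyperfinite $\rm II_1$ factor $R$, which has many tensor decompositions. The role of Proposition \ref{rigid} is to prevent these decompositions from extending to $P$.

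The isomorphism $P^{\ovt2}\simeq P^{\ovt3}$ is not caused by absorption of $R$, since by Theorem \ref{thmB}(3) no $P^{\ovt n}$ has $R$ as a tensor component. These factors have only trivial central \textit{sequences} by Theorem \ref{thmB}(4). Being hyperfinite, they do have nontrivial central \textit{nets}, so they are not full in the sense of \cite{IM19}. Our method does not decide the Question for factors with separable predual, nor whether every full prime $\rm II_1$ factor is strongly prime.

\end{document}
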